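\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,enumerate}
\usepackage[a4paper,top=3.3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\tw}{tw}
\newcommand{\ta}{\textup{tree-}\alpha}
\def\dd{\hbox{-}}

\newcounter{tbox}
\newcommand{\sta}[1]{\par\medskip\refstepcounter{tbox}\noindent\parbox{\textwidth}{(\thetbox) \emph{#1}}\par\medskip}

\title[Thetas and tree decompositions]{Thetas and tree decompositions.\\ Logarithmic tree-independence number for even-hole-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A theta is a subdivision of $K_{2,3}$. We prove that for every integer $r$ there is a constant $c_r$ such that if a graph $G$ has no induced theta and no induced line graph of a subdivided $r\times r$ wall, then $G$ has tree-independence number at most $c_r\log(2\alpha(G))$. In particular, $n$-vertex even-hole-free graphs have tree-independence number $O(\log n)$, where the previous bound was $O(\log^{10}n)$. They also have treewidth $O(\omega\log n)$, where $\omega$ is the clique number; this strengthens the Sintiari--Trotignon conjecture to a bound linear in $\omega$. Neither the logarithm nor the linear factor can be improved. As a consequence, \textsc{Maximum Weight Stable Set} can be solved in time $n^{O(\log n)}$ on all these graphs.
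\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Graphs are finite and simple, and logarithms have base $2$. We identify a set of vertices with the subgraph it induces. For $A\subseteq V(G)$, let $N(A)$ be the set of vertices outside $A$ with a neighbor in $A$, let $N[A]=A\cup N(A)$, and let $N_D(A)=N(A)\cap D$. Two disjoint sets are \emph{complete} to each other if all edges between them are present. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them; otherwise they \emph{touch}. A \emph{path} in a graph is always induced, and $P^*$ denotes the path $P$ without its ends. We write $\alpha(A)$ and $\omega(A)$ for the largest size of a stable set and of a clique in $A$. A graph is \emph{$\mathcal F$-free} if none of its induced subgraphs is isomorphic to a member of $\mathcal F$. A \emph{hole} is an induced cycle of length at least four.

A \emph{tree decomposition} of $G$ assigns a \emph{bag} $\chi(t)\subseteq V(G)$ to each node $t$ of a tree, so that each edge of $G$ lies in a bag, and the nodes whose bags contain any given vertex form a non-empty subtree. The \emph{treewidth} $\tw(G)$ is the minimum of $\max_t|\chi(t)|-1$ over all tree decompositions. The \emph{tree-independence number} $\ta(G)$ is the minimum of $\max_t\alpha(\chi(t))$; see \cite{DMS}. In bounds on these parameters, $G$ has $n\geq1$ vertices.

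Sintiari and Trotignon \cite{ST} constructed (even hole, $K_4$)-free graphs of treewidth $\Omega(\log n)$, and conjectured a matching upper bound. Abrishami, Alecu, Chudnovsky, Hajebi and Spirkl \cite{TWX} proved that $\tw(G)\leq c_t\log n$ for (even hole, $K_t$)-free graphs that also exclude what they call generalized $t$-pyramids. The extra hypothesis was later removed:

\begin{theorem}[Chudnovsky, Gartland, Hajebi, Lokshtanov, Spirkl \cite{TWXV}]\label{oldtw}
For every $t$ there is a constant $c_t$ such that every (even hole, $K_t$)-free graph $G$ satisfies $\tw(G)\leq c_t\log n$.
\end{theorem}

With no assumption on cliques, the same authors obtained a polylogarithmic bound:

\begin{theorem}[Chudnovsky, Gartland, Hajebi, Lokshtanov, Spirkl \cite{TIIV}]\label{oldta}
There is a constant $c$ such that every even-hole-free graph $G$ with $n>1$ satisfies $\ta(G)\leq c\log^{10}n$.
\end{theorem}

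We prove a common strengthening of these results.

\begin{theorem}\label{ehf}
There is a constant $c$ such that every even-hole-free graph $G$ satisfies
$$\ta(G)\leq c\log(2\alpha(G))\qquad\text{and}\qquad \tw(G)\leq c\,\omega(G)\log(2\alpha(G)).$$
\end{theorem}

Both bounds are tight up to the value of $c$, the second one simultaneously in $\omega$ and $\alpha$; see Section~\ref{sec:proof}.

The proof applies to a much larger class. A \emph{theta} is a subdivision of $K_{2,3}$ (possibly $K_{2,3}$ itself), and a \emph{prism} is the line graph of a theta. Each of these contains an even hole. Let $\mathcal L_r$ be the family of line graphs of subdivisions of the $r\times r$ wall (the hexagonal grid), and let $\mathcal H_r$ be the class of (theta, $\mathcal L_r$)-free graphs. A large enough wall has a theta as a subgraph. Hence there is an integer $r_0$ such that $\mathcal H_{r_0}$ contains all (theta, prism)-free graphs. In particular, $\mathcal H_{r_0}$ contains all even-hole-free graphs, and the wider class of ($C_4$, theta, prism, even wheel)-free graphs studied in \cite{TWX,TWXV}. Our main result is:

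\begin{theorem}\label{main}
For every integer $r\geq 1$ there is a constant $c_r$ such that every $G\in\mathcal H_r$ satisfies
$$\ta(G)\leq c_r\log(2\alpha(G))\qquad\text{and}\qquad \tw(G)\leq \omega(G)^{c_r}\log(2\alpha(G)).$$
\end{theorem}

The exclusion of $\mathcal L_r$ cannot be dropped, since line graphs of walls are theta-free and have tree-independence number of order $\sqrt n$.

Apart from even-hole-free graphs, the closest earlier results exclude pyramids as well as thetas. (A \emph{pyramid} is obtained from $K_4$ by subdividing two or three of the edges at one vertex.) For graphs with no three-path-configuration, which form a subclass of the (theta, pyramid, prism)-free graphs, logarithmic treewidth under bounded clique number was proved in \cite{TWIII}. The tree-independence number of these graphs was shown to be $O(\log^2n)$ in \cite{TIII}, and recently $O(\log n)$ in \cite{TIVIII}. For the pyramid-free members of $\mathcal H_r$, Chudnovsky and Codsi \cite{TIVI} proved that $\tw(G)\leq\omega(G)^{c}\log n$ and $\ta(G)\leq\log^{c}n$ (for $n\geq3$), where $c$ depends on $r$. Theorem~\ref{main} implies all of these bounds, up to the values of the constants.

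\subsection{Contributions beyond the main result}

Theorem~\ref{main} rests on two statements about separators. A set $S\subseteq V(G)\setminus\{a,b\}$ \emph{separates} $a$ from $b$ if they lie in different components of $G\setminus S$. The first statement holds for all theta-free graphs.

\begin{theorem}\label{pair}
There is a constant $c$ such that in every theta-free graph $G$, every two distinct non-adjacent vertices are separated by a set $S$ with $\alpha(S)\leq c\log(2\alpha(G))$.
\end{theorem}

A bound of order $\log n$ was known for graphs with no three-path-configuration \cite{TIII}, and a polylogarithmic one for (theta, pyramid)-free graphs \cite{TIVI}.

A \emph{weight function} on $G$ is a map $w:V(G)\to[0,1]$ of total weight at most $1$. A set is \emph{big} if its weight exceeds $\frac12$, and $S$ is a \emph{$w$-balanced separator} if $G\setminus S$ has no big component.

\begin{theorem}\label{dom}
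For every integer $r\geq1$ there is an integer $d$ such that for every $G\in\mathcal H_r$ and every weight function $w$ on $G$, there is a set $Y\subseteq V(G)$ with $|Y|\leq d$ for which $N[Y]$ is a $w$-balanced separator.
\end{theorem}

This extends the corresponding theorems for even-hole-free graphs \cite{TWXV} and for the pyramid-free members of $\mathcal H_r$ \cite{TIVI}.

\subsection{Proof outline and organization}

The plan of combining a theorem like \ref{pair} with a theorem like \ref{dom} comes from \cite{TWXV}. That the combination costs only a constant factor in the tree-independence number follows from work of Hajebi and Spirkl \cite{HS}, as was observed in \cite{TIVIII}. Our main structural tool is the three-in-a-tree theorem \cite{CS}, which was used for related purposes in \cite{CPPT,TIV,TIVI}. We do not use wheels, hubs or degeneracy partitions.

Most of the work goes into Theorem~\ref{pair}. We first show that, after deleting a set of bounded stability number, boundedly many neighbors of $a$ have neighbors outside $N[a]$ on all paths from $a$ to $b$. To do so, we follow each path from $a$ until its neighborhood becomes expensive to cut off from $b$. If no suitable set of neighbors exists, then we find seven pairwise anticomplete initial segments of this kind, and the three-in-a-tree theorem gives a contradiction.

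This reduces the problem to separating two neighbors of $a$. These are joined through $a$ by a path that avoids the rest of the problem, and so two more paths suffice to form a theta. We call such a problem ``narrow''. In a narrow problem, the bounded set of neighbors can be replaced by a single vertex. Its neighborhood splits the graph into two anticomplete sides. Each side is again a narrow problem, and it is enough to solve either one. We choose the side with smaller stability number, which yields the logarithm. The use of a recursion of this kind was suggested by the treatment of pairs of vertices in \cite{TIII}.

Section~\ref{sec:prelim} collects some known tools, and Section~\ref{sec:esd} develops what we need about extended strip decompositions. Theorem~\ref{dom} is proved in Section~\ref{sec:dom}. Section~\ref{sec:barrier} finds the bounded set of neighbors, and Section~\ref{sec:pair} proves Theorem~\ref{pair}. We deduce Theorems~\ref{ehf} and~\ref{main} in Section~\ref{sec:proof}, and turn to algorithms in Section~\ref{sec:alg}.

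\section{Hitting sets and balanced separators}\label{sec:prelim}

Nothing in this section is new, but the proofs are short and we include them. We use the inequality $\alpha(A\cup B)\leq\alpha(A)+\alpha(B)$ without comment.

\begin{lemma}\label{basic}
Let $G$ be theta-free, and let $u,v$ be distinct non-adjacent vertices.
\begin{enumerate}[\rm(a)]
\item There are no three pairwise anticomplete connected subsets of $G\setminus\{u,v\}$ each containing a neighbor of $u$ and a neighbor of $v$. In particular, $\alpha(N(u)\cap N(v))\leq2$.
\item If $A$ is complete to $B$, then $\alpha(A)\leq 2$ or $B$ is a clique.
\item If $A_1,\dots,A_k$ are pairwise complete and $\alpha(A_1)\geq\alpha(A_i)$ for all $i$, then $\alpha(A_2\cup\dots\cup A_k)\leq2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), paths from $u$ to $v$ through the three sets would form a theta. Statement (b) follows from (a). For (c), if $\alpha(A_1)\leq2$ then $\alpha(A_1\cup\dots\cup A_k)\leq2$, and otherwise (b) applies.
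\end{proof}

\subsection{Hitting sets}

The following is a special case of \cite[Lemma 6.2]{HS}; see also \cite{HS2}.

\begin{lemma}[Hajebi and Spirkl \cite{HS}]\label{hit}
For every integer $s\geq1$ there is an integer $h(s)\geq 1$ with the following property. Let $G$ be theta-free, and let $\mathcal F$ be a family of non-empty subsets of $V(G)$, each of size at most $s$. Then either $\mathcal F$ has three pairwise anticomplete members, or some set $Z$ with $\alpha(Z)\leq h(s)$ meets every member of $\mathcal F$.
\end{lemma}

\begin{proof}
Let $q=8s^2$, $\varepsilon=q^{-3}$ and $h(s)=sq^4$. We may assume that $\mathcal F\neq\emptyset$. Let $\mathcal K$ be the family of all $K\subseteq V(G)$ with $\alpha(K)\leq q$. Suppose first that there is a random member $K$ of $\mathcal K$ that meets each fixed member of $\mathcal F$ with probability at least $\varepsilon$. Then $Z=\{v:\Pr(v\in K)\geq\varepsilon/s\}$ meets every member of $\mathcal F$. Every stable set $I\subseteq Z$ satisfies $|I|\varepsilon/s\leq\mathbb E|I\cap K|\leq q$, and so $\alpha(Z)\leq h(s)$.

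Otherwise, by the minimax theorem, there is a random member $F$ of $\mathcal F$ that meets each fixed member of $\mathcal K$ with probability at most $\varepsilon$. Let $U$ be the set of vertices $v$ such that $F$ meets $N[v]$ with probability at least $1/(4s)$. Suppose that $\{v_1,\dots,v_q\}\subseteq U$ is a stable set of size $q$. The expected number of indices $i$ such that $F$ meets $N[v_i]$ is at least $2s$. But this number is at most $s$ unless $F$ meets $N[v_i]\cap N[v_j]$ for some $i\neq j$, and these intersections belong to $\mathcal K$ by Lemma~\ref{basic}(a). So the expectation is at most $s+q\binom q2\varepsilon<2s$, a contradiction.

Hence $U\in\mathcal K$. It follows that two independent copies of $F$ touch with probability at most $\varepsilon+s/(4s)<\frac13$. So three independent copies are pairwise anticomplete with positive probability.
\end{proof}

\subsection{Balanced separators}

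Note that $G\setminus S$ has at most one big component, and that if $S\subseteq S'$, then a big component of $G\setminus S'$ lies in a big component of $G\setminus S$. The next lemma is the Gy\'arf\'as path argument.

\begin{lemma}[see \cite{CPPT}]\label{gyarfas}
For every weight function $w$ on a graph $G$ there is a path $P$, possibly empty, such that $N[P]$ is a $w$-balanced separator.
\end{lemma}

\begin{proof}
We may assume that $G$ has a big component $B_0$; choose $p_1\in B_0$. Suppose that $p_1\dd\cdots\dd p_k$ is a path and $p_k$ touches the big component $B_{k-1}$ of $G\setminus N[\{p_1,\dots,p_{k-1}\}]$. If $G\setminus N[\{p_1,\dots,p_k\}]$ has a big component $B_k$, then $B_k\subsetneq B_{k-1}$, and any $p_{k+1}\in B_{k-1}\cap N(B_k)$ extends the path. This process must stop.
\end{proof}

\begin{lemma}[Chudnovsky, Hajebi, Lokshtanov, Spirkl \cite{TIII}]\label{septotd}
Let $k\geq1$ be an integer. If for every weight function $w$ on $G$ there is a $w$-balanced separator $S$ with $\alpha(S)\leq k$, then $\ta(G)\leq5k$.
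\end{lemma}

\begin{proof}
We show by induction on $|G'|$ that whenever $W\subseteq G'\subseteq G$ and $\alpha(W)\leq4k$, the graph $G'$ has a tree decomposition in which some bag contains $W$ and all bags have stability number at most $5k$. If $\alpha(G')\leq4k$, one bag suffices. Otherwise, enlarge $W$ until $\alpha(W)=4k$, and let $I\subseteq W$ be stable of size $4k$. The uniform weight function on $I$ yields $S\subseteq G'$ with $\alpha(S)\leq k$ such that $|C\cap I|\leq2k$ for every component $C$ of $G'\setminus S$. At least $k$ vertices of $I$ lie outside $C\cup S$, and so $C\cup S\neq G'$ and $\alpha(W\cap C)\leq3k$. Apply induction to each graph $C\cup S$ with the set $(W\cap C)\cup S$, and join the bags containing these sets to a new bag $W\cup S$.
\end{proof}

\section{Extended strip decompositions}\label{sec:esd}

A set $M\subseteq V(G)$ is \emph{constricted} if no induced tree of $G$ contains three vertices of $M$. An \emph{extended strip decomposition} of $(G,M)$ consists of a graph $H$, a partition of $V(G)$ into possibly empty sets $\eta(o)$ indexed by the vertices, edges and triangles $o$ of $H$, and a set $\eta(e,x)\subseteq\eta(e)$ for each edge $e$ of $H$ and each end $x$ of $e$, such that:
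\begin{enumerate}[(i)]
\item If distinct edges $e,f$ have a common end $x$, then $\eta(e,x)$ is complete to $\eta(f,x)$.
\item Every other edge of $G$ between different parts of the partition either joins some $\eta(x)$ to some $\eta(e,x)$, or joins $\eta(\Delta)$ to $\eta(e,x)\cap\eta(e,y)$, where $e=xy$ is an edge of the triangle $\Delta$.
\item There are distinct vertices $\ell_t$ $(t\in M)$ of degree one in $H$ such that $\eta(e_t,\ell_t)=\{t\}$, where $e_t$ is the edge incident with $\ell_t$.
\end{enumerate}

\begin{theorem}[Chudnovsky and Seymour \cite{CS}]\label{three}
If $G$ is connected and $M\subseteq V(G)$ is constricted with $|M|\geq2$, then $(G,M)$ has an extended strip decomposition.
\end{theorem}

We call the sets $\eta(e)$, for $e\in E(H)$, the \emph{strips}, and we write $\Pi(x)=\bigcup_{e\ni x}\eta(e,x)$. In the next two lemmas, $G$ is connected, $|M|\geq3$, and $(H,\eta)$ is an extended strip decomposition of $(G,M)$. An isolated vertex $x$ of $H$ then has $\eta(x)=\emptyset$, so we always assume that there is no such vertex.

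\begin{lemma}\label{transit}
The following hold.
\begin{enumerate}[\rm(a)]
\item Let $P$ be a path with distinct ends $p\in\eta(e)$ and $p'\in\eta(f)$, where $e,f\in E(H)$, such that $P^*$ meets no strip. If $e\neq f$ or $P^*\neq\emptyset$, then $e$ and $f$ have a common end $x$ with $p\in\eta(e,x)$ and $p'\in\eta(f,x)$.
\item For $t\in M$, the end of $e_t$ other than $\ell_t$ has degree at least two. In particular, the edges $e_t$ are distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
If $P^*=\emptyset$, then (a) is immediate from (ii). Otherwise, by (ii), $P^*$ lies in a single set $\eta(x)$ or $\eta(\Delta)$. In the first case $x$ is as required. In the second case $e$ and $f$ are edges of $\Delta$, and any common end is as required.

If (b) fails, then by (a) and the connectivity of $G$, the only non-empty strip is $\eta(e_t)$. Then $\ell_{t'}$ is an end of $e_t$ for every $t'\in M$, contrary to $|M|\geq3$.
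\end{proof}

The next lemma is a variant of \cite[Lemma 6.8]{CPPT}.

\begin{lemma}\label{touch}
Let $\mathcal P$ be a set of pairwise anticomplete paths, each with an end in $M$. Let $B\subseteq G$ be connected, let $F$ be the set of edges of $H$ whose strips meet $B$, and let $W$ be the set of ends of the edges in $F$. Then at most $\max\{1,|W|\}$ members of $\mathcal P$ touch $B$.
\end{lemma}

\begin{proof}
We first show:

\sta{\label{onepath}For every $x\in V(H)$, at most one member of $\mathcal P$ meets $\Pi(x)$.}

Say that $P\in\mathcal P$ \emph{owns} $x$ if $P$ meets $\Pi(x)$ and $\Pi(x)\subseteq N[P]$. In that case no other member meets $\Pi(x)$. We claim that if $P$ meets a strip $\eta(e)$, then $P$ owns an end of $e$. Let $t\in M$ be an end of $P$. If $e=e_t$, then $P$ owns $\ell_t$. Otherwise $P$ meets at least two strips, and by Lemma~\ref{transit}(a) it meets both $\eta(e,y)$ and $\eta(f,y)$ for some end $y$ of $e$ and some $f\neq e$. By (i), $P$ owns $y$.

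Now suppose that two members meet $\Pi(x)$. By (i), they meet the same set $\eta(e,x)$. Neither owns $x$, so both own the other end of $e$, which is impossible. This proves \eqref{onepath}.

\medskip

If $F=\emptyset$, then $B$ lies in a set $A$ of the form $\eta(x)$ or $\eta(\Delta)$. Since $A\cap M=\emptyset$, every member of $\mathcal P$ that touches $B$ meets $N(A)$. Every two vertices of $N(A)$ lie in a common set $\Pi(y)$, so by \eqref{onepath} there is at most one such member.

If $F\neq\emptyset$, let $A$ be the union of the sets $\eta(e)$ with $e\in F$, the sets $\eta(x)$ with $x\in W$, and the sets $\eta(\Delta)$ where $\Delta$ has an edge in $F$. Then $B\subseteq A$ by (ii). By (ii) and (iii), both $N(A)$ and $A\cap M$ lie in $\bigcup_{x\in W}\Pi(x)$. A member of $\mathcal P$ that touches $B$ either meets $N(A)$ or is contained in $A$, and so it meets $\Pi(x)$ for some $x\in W$. Now \eqref{onepath} completes the proof.
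\end{proof}

We derive two consequences, in which $G$ need not be connected.

\begin{lemma}\label{seven}
Let $G$ be theta-free and let $b\in V(G)$. Let $P_1,\dots,P_7$ be pairwise anticomplete paths, let $t_i$ be an end of $P_i$, and assume that $M=\{t_1,\dots,t_7\}$ is constricted. Then there is a set $Z\subseteq G\setminus b$ with $\alpha(Z)\leq12$ such that the component of $G\setminus Z$ containing $b$ is anticomplete to some $P_i$.
\end{lemma}

\begin{proof}
If the component of $G$ containing $b$ does not contain $M$, take $Z=\emptyset$. So we may assume that $G$ is connected. Let $(H,\eta)$ be given by Theorem~\ref{three}. For $x\in V(H)$, choose an edge $f_x$ incident with $x$ with $\alpha(\eta(f_x,x))$ maximum, and let $K(x)=\Pi(x)\setminus\eta(f_x,x)$. By Lemma~\ref{basic}(c), $\alpha(K(x))\leq2$.

Let $b\in\eta(o)$, and let $W_0$ be the set of the (at most three) vertices of $o$. Let $F$ consist of the edges of $H$ with both ends in $W_0$, and the edges $f_x$ with $x\in W_0$. Let $W$ be the set of ends of the edges in $F$. Then $W_0\subseteq W$ and $|W|\leq6$. Set $Z=\bigl(\bigcup_{x\in W}K(x)\bigr)\setminus b$. By Lemma~\ref{touch}, it suffices to show that $G\setminus Z$ has no path from $b$ to a strip $\eta(f)$ with $f\notin F$.

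Suppose that $P$ is a shortest such path, ending at $p'\in\eta(f)$. Then $p'\neq b$, and so $p'\notin K(x)$ for all $x\in W$. Assume first that $P\setminus p'$ meets no strip. Then $P\setminus p'\subseteq\eta(o)$. So either $o$ is a triangle containing $f$, or $o$ is a vertex $x$ and $p'\in\Pi(x)\setminus K(x)$, whence $f=f_x$. In both cases $f\in F$, a contradiction.

So let $p$ be the last vertex of $P\setminus p'$ that lies in a strip, say $\eta(e)$; then $e\in F$. By Lemma~\ref{transit}(a), $p\in\eta(e,x)$ and $p'\in\eta(f,x)$ for some $x\in W$. Since $p'\notin K(x)$, we have $f=f_x$. Thus $p\in K(x)\setminus Z$, and so $p=b$. But then $o=e$ and $x\in W_0$, and again $f\in F$. This proves Lemma~\ref{seven}.
\end{proof}

By the grid theorem of Robertson and Seymour \cite{RS}, there is an integer $g=g(r)$ such that every graph of treewidth at least $g$ has a subdivision of the $r\times r$ wall as a subgraph. The next lemma is essentially a combination of results of \cite{TIV} and \cite{CPPT}. We give a direct proof.

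\begin{lemma}\label{threepaths}
Let $G$ be $\mathcal L_r$-free, with a weight function $w$. Let $P_1,P_2,P_3$ be pairwise anticomplete paths, let $t_i$ be an end of $P_i$, and assume that $M=\{t_1,t_2,t_3\}$ is constricted. Then there is a set $Y\subseteq V(G)$ with $|Y|\leq4g$ such that no big component of $G\setminus N[Y]$ touches all three paths.
\end{lemma}

\begin{proof}
If no component of $G$ contains $M$, take $Y=\emptyset$. So we may assume that $G$ is connected. Let $(H,\eta)$ be given by Theorem~\ref{three}. A \emph{rung} of an edge $e=xy$ is a path $p_1\dd\cdots\dd p_k$ in $\eta(e)$, possibly with $k=1$, that meets $\eta(e,x)$ exactly in $p_1$ and meets $\eta(e,y)$ exactly in $p_k$. Let $H_0$ be the spanning subgraph of $H$ formed by the edges that have a rung. Choosing one rung for each edge of a subgraph of $H_0$, we obtain in $G$ an induced line graph of a subdivision of that subgraph. Hence $\tw(H_0)<g$.

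For $B\subseteq G$, let $\tau(B)$ be the set of all $x\in V(H)$ such that $B$ meets $\eta(e,x)$ for at least two edges $e$.

\sta{\label{tauconn}If $B$ is connected and touches $P_1,P_2$ and $P_3$, then $\tau(B)$ is non-empty and connected in $H_0$.}

By Lemma~\ref{touch}, $B$ meets at least two strips, and so $\tau(B)\neq\emptyset$ by Lemma~\ref{transit}(a). Let $x,x'\in\tau(B)$, take a path in $B$ from $\Pi(x)$ to $\Pi(x')$, and cut it wherever it passes from one strip to another. By Lemma~\ref{transit}(a), we obtain vertices $x=x_0,x_1,\dots,x_k=x'$ of $\tau(B)$ and, for each $i\geq1$, an edge $e_i$ and a path from $\eta(e_i,x_{i-1})$ to $\eta(e_i,x_i)$ that meets no strip other than $\eta(e_i)$. Suppose that $x_{i-1}\neq x_i$. A minimal subpath between these two sets has exactly one vertex in each of them. By Lemma~\ref{transit}(a) with $e=f=e_i$, it has no vertex outside $\eta(e_i)$. So it is a rung, and $x_{i-1}x_i\in E(H_0)$. This proves \eqref{tauconn}.

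\medskip

For $x\in\tau(V(G))$, let $Y_x$ consist of two vertices from different sets $\eta(e,x)$; then $\Pi(x)\subseteq N[Y_x]$. For all other $x$ let $Y_x=\emptyset$. Suppose that the lemma fails. Then for every $W\subseteq V(H)$ with $|W|\leq2g$, the graph $G\setminus N[\bigcup_{x\in W}Y_x]$ has a big component $B_W$ that touches all three paths. Note that $\tau(B_W)\cap W=\emptyset$.

If $|W|,|W'|\leq g$, then $B_{W\cup W'}\subseteq B_W\cap B_{W'}$. So, by \eqref{tauconn}, the sets $\tau(B_W)$ with $|W|\leq g$ are connected in $H_0$ and pairwise intersect. By the Helly property of subtrees, some bag $W_0$ of an optimal tree decomposition of $H_0$ meets all of them. But $|W_0|\leq g$ and $W_0$ misses $\tau(B_{W_0})$, a contradiction. This proves Lemma~\ref{threepaths}.
\end{proof}

\section{Dominating a balanced separator}\label{sec:dom}

As in \cite{TWXV,TIV,TIVI}, we start from the path of Lemma~\ref{gyarfas}. Rather than analyzing how vertices attach to this path, we apply Lemma~\ref{threepaths} twice.

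\begin{proof}[Proof of Theorem~\ref{dom}]
Let $d_1=4g+5$, $d_2=4g+3d_1+1$ and $d=3d_2+2$. For $A\subseteq V(G)$, let $\rho(A)$ be the least size of a set $Y$ such that no big component of $G\setminus N[Y]$ touches $A$. Then $\rho$ is monotone and subadditive, and $\rho(A)\leq|A|$.

\sta{\label{lift}Let $G',Y_0\subseteq G$ be such that every big component of $G\setminus N[Y_0]$ lies in $G'$. Let $P_1,P_2,P_3$ be pairwise anticomplete paths in $G'$, let $t_i$ be an end of $P_i$, and assume that $\{t_1,t_2,t_3\}$ is constricted in $G'$. Then $\rho(P_i)\leq|Y_0|+4g$ for some $i$.}

Let $Y$ be given by Lemma~\ref{threepaths} applied to $G'$ and the restriction of $w$. If $G\setminus N[Y_0\cup Y]$ has a big component, then it lies in a big component of $G'\setminus N[Y]$, and so it is anticomplete to some $P_i$. This proves \eqref{lift}.

\sta{\label{claw}Let $v\in V(G)$, and let $Q_1,Q_2,Q_3$ be pairwise anticomplete paths in $G\setminus v$. Assume that for each $i$, the vertex $v$ has a unique neighbor $x_i$ in $Q_i$, and that $x_i$ is an end of $Q_i$. Then $\rho(Q_i)<d_1$ for some $i$.}

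We may assume that each $Q_i$ has at least two vertices. Let $Y_0=\{v,x_1,x_2,x_3\}$ and $G'=(G\setminus N[Y_0])\cup Q_1\cup Q_2\cup Q_3$. Each $x_i$ has degree one in $G'$, and $v$ has no other neighbors in $G'$. So a minimal induced tree of $G'$ containing $x_1,x_2,x_3$ would form a theta with $v$. Hence $\{x_1,x_2,x_3\}$ is constricted in $G'$, and \eqref{claw} follows from \eqref{lift}.

\medskip

Let $P$ be as in Lemma~\ref{gyarfas}. Every big connected set touches $P$, so it suffices to show that $\rho(P)\leq d$. Suppose not. Adding a vertex to a set increases $\rho$ by at most one. Thus we can, three times in succession, remove from $P$ an initial segment with $\rho$-value $d_2$, together with the next vertex. This gives pairwise anticomplete paths $P_1,P_2,P_3$ with $\rho(P_i)=d_2$. Let $t_i$ be an end of $P_i$, and let $Q_i$ be a subpath of $P_i$ containing $t_i$ with $\rho(Q_i)=d_1$. Let
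$$G'=(G\setminus N[Q_1\cup Q_2\cup Q_3])\cup P_1\cup P_2\cup P_3.$$
Since $\rho(Q_1\cup Q_2\cup Q_3)\leq3d_1$, there is a set $Y_0$ with $|Y_0|\leq3d_1$ such that every big component of $G\setminus N[Y_0]$ lies in $G'$. As $d_2>3d_1+4g$, it follows from \eqref{lift} that some induced tree of $G'$ contains $t_1,t_2,t_3$. Let $T$ be a minimal such tree.

In $G'$, all neighbors of vertices of $Q_i$ lie in $P_i$. Consequently the leaves of $T$ are $t_1,t_2,t_3$, the vertex $v$ of degree three in $T$ lies in no $Q_i$, and the component of $T\setminus v$ containing $t_i$ contains $Q_i$. So all three components of $T\setminus v$ have $\rho$-value at least $d_1$, contrary to \eqref{claw}. This proves Theorem~\ref{dom}.
\end{proof}

\section{Rays and barriers}\label{sec:barrier}

Throughout this section, $G$ is theta-free, and $a,b$ are distinct non-adjacent vertices with no common neighbor. Write
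$$X=N(a)\qquad\text{and}\qquad D=G\setminus N[a].$$
A \emph{leg} is a path whose first vertex is in $X$ and whose other vertices are in $D$. A \emph{ray} is a leg whose last vertex is $b$. Thus a subset of $G\setminus\{a,b\}$ separates $a$ from $b$ if and only if it meets every ray.

A \emph{barrier of cost at most $k$} is a set of the form $N_D(Y)\cup Z$, where $Y\subseteq X$, $Z\subseteq G\setminus\{a,b\}$ and $|Y|+\alpha(Z)\leq k$. No barrier contains $b$. The union of barriers of costs at most $k$ and $k'$ is a barrier of cost at most $k+k'$.

\begin{theorem}\label{barrier}
There is an absolute constant $\kappa$ such that some barrier of cost at most $\kappa$ meets every ray.
\end{theorem}

\begin{proof}
Let $h=h(2)$ be as in Lemma~\ref{hit}, let $\kappa=3^{12}(h+42)$, and suppose that there is no such barrier. Call a leg $Q$ \emph{light} if there is a barrier $S$ of cost at most $19$ such that the component of $D\setminus S$ containing $b$ is anticomplete to $Q$. Otherwise $Q$ is \emph{heavy}. A leg with a single vertex $x$ is light, as $S=N_D(x)$ shows. A leg containing a neighbor of $b$ is heavy.

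\sta{\label{noseven}There are no seven pairwise anticomplete heavy legs.}

Suppose that $Q_1,\dots,Q_7$ are such legs, and let $M$ be the set of their first vertices. Let $G'=(D\setminus N(M))\cup Q_1\cup\dots\cup Q_7$. Then $b\in G'$, every vertex of $M$ has degree one in $G'$, and $N(a)\cap G'=M$. So a minimal induced tree of $G'$ containing three vertices of $M$ would form a theta with $a$. Hence $M$ is constricted in $G'$. Let $Z$ be given by Lemma~\ref{seven} applied to $G'$. Then $S=N_D(M)\cup Z$ is a barrier of cost at most $7+12$, and $D\setminus S\subseteq G'\setminus Z$. So some $Q_i$ is light. This proves \eqref{noseven}.

\medskip

For every ray $R$, the leg $R\setminus b$ is heavy. Let $Q(R)$ be the shortest heavy initial segment of $R$. Let $x(R)\in X$ and $v(R)\in D\setminus b$ be its ends, and write $J(R)=\{x(R),v(R)\}$. The leg $Q'(R)=Q(R)\setminus v(R)$ is light.

\sta{\label{avoid}For every ray $R$ there is a barrier $S(R)$ of cost at most $20$ with the following property. If a ray $R'$ is disjoint from $S(R)$, and $J(R')$ is anticomplete to $J(R)$, then $R'$ is anticomplete to $Q'(R)$.}

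Let $S$ be a barrier of cost at most $19$ such that the component $B$ of $D\setminus S$ containing $b$ is anticomplete to $Q'(R)$. Let $K$ be the set of vertices of $X$ with a neighbor in $B$ and a neighbor in $Q(R)^*$. If $K\neq\emptyset$, then $\{a\}$, $B$ and $Q(R)^*$ are pairwise anticomplete connected sets, each containing a neighbor of every vertex of $K$. So $K$ is a clique by Lemma~\ref{basic}(a). Set $S(R)=S\cup K$.

Let $R'$ be as in the statement. Then $R'\setminus x(R')\subseteq B$. The vertex $x(R')$ has a neighbor in $B$ and is not in $K$, so it has no neighbor in $Q(R)^*$. By assumption, it is distinct from and non-adjacent to $x(R)$. This proves \eqref{avoid}.

\medskip

For a set $\mathcal R$ of rays, let $\mu(\mathcal R)$ be the least cost of a barrier that meets every member of $\mathcal R$. For $R\in\mathcal R$, let $\mathcal R_R$ be the set of all $R'\in\mathcal R$ such that $R'$ is disjoint from $S(R)$ and $J(R')$ is anticomplete to $J(R)$.

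\sta{\label{select}If $\mu(\mathcal R)>h$, then there exists $R\in\mathcal R$ with $\mu(\mathcal R_R)+42\geq\frac13(\mu(\mathcal R)+42)$.}

No set $Z$ with $\alpha(Z)\leq h$ meets $J(R)$ for all $R\in\mathcal R$, for otherwise $Z\setminus\{a,b\}$ would be a barrier showing that $\mu(\mathcal R)\leq h$. By Lemma~\ref{hit}, there are $R_1,R_2,R_3\in\mathcal R$ such that $J(R_1),J(R_2),J(R_3)$ are pairwise anticomplete. Let $Z$ be the set of vertices other than $a,b$ that lie in at least two of the sets $N[J(R_i)]$. By Lemma~\ref{basic}(a), $\alpha(Z)\leq3\cdot4\cdot2=24$.

Let $R'\in\mathcal R$ be disjoint from $Z\cup S(R_1)\cup S(R_2)\cup S(R_3)$. Each of the two vertices of $J(R')$ lies in at most one set $N[J(R_i)]$, and so $R'\in\mathcal R_{R_i}$ for some $i$. It follows that $\mu(\mathcal R)\leq24+60+\sum_{i=1}^3\mu(\mathcal R_{R_i})$. This proves \eqref{select}.

\medskip

The set of all rays has $\mu$-value greater than $\kappa$. Starting from this set, and replacing $\mathcal R$ by $\mathcal R_R$ each time, we can therefore apply \eqref{select} thirteen times. We obtain rays $R_1,\dots,R_{13}$ such that the sets $J(R_i)$ are pairwise anticomplete, and $R_j$ is disjoint from $S(R_i)$ whenever $i<j$. Write $Q_i=Q(R_i)$, $Q_i'=Q'(R_i)$ and $v_i=v(R_i)$.

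By \eqref{avoid}, $Q_j$ is anticomplete to $Q_i'$ for $i<j$. In particular, $Q_1',\dots,Q_{13}'$ are pairwise anticomplete. As $v_i$ has a neighbor in $Q_i'$, it belongs to none of them. Since the vertices $v_i$ are distinct and pairwise non-adjacent, it follows that for $i<j$, the legs $Q_i$ and $Q_j$ touch only if $v_i$ has a neighbor in $Q_j'$. Every $Q_j'$ contains a neighbor of $a$. So Lemma~\ref{basic}(a), applied to $a$ and $v_i$, shows that for each $i$ there is at most one such $j>i$.

Hence the graph on $\{1,\dots,13\}$ that records which legs touch is a forest. It has a stable set of size seven, contrary to \eqref{noseven}. This proves Theorem~\ref{barrier}.
\end{proof}

We will use Theorem~\ref{barrier} in the following form. Let $\kappa'=3(\kappa+h(\kappa))$.

\begin{theorem}\label{covers}
There are pairwise anticomplete, possibly empty, sets $Y_1,Y_2,Y_3\subseteq X$, each of size at most $\kappa$, and a set $Z\subseteq G\setminus\{a,b\}$ with $\alpha(Z)\leq\kappa'$, such that every ray disjoint from $Z$ meets each of $N_D(Y_1)$, $N_D(Y_2)$ and $N_D(Y_3)$.
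\end{theorem}

\begin{proof}
Let $\mathcal F$ be the family of all $Y\subseteq X$ with $|Y|\leq\kappa$ for which there is a set $Z_Y\subseteq G\setminus\{a,b\}$ with $\alpha(Z_Y)\leq\kappa+h(\kappa)$ such that $N_D(Y)\cup Z_Y$ meets every ray. It suffices to find pairwise anticomplete $Y_1,Y_2,Y_3\in\mathcal F$. If $\emptyset\in\mathcal F$, take all three to be empty.

Otherwise, by Lemma~\ref{hit}, we may assume that some $F\subseteq X$ with $\alpha(F)\leq h(\kappa)$ meets every member of $\mathcal F$. Apply Theorem~\ref{barrier} to $G\setminus F$, obtaining a barrier $N_D(Y)\cup Z$ with $Y\subseteq X\setminus F$. Then $N_D(Y)\cup Z\cup F$ meets every ray of $G$. So $Y$ is a member of $\mathcal F$ disjoint from $F$, a contradiction.
\end{proof}

\section{Separating two vertices}\label{sec:pair}

Let $a,b$ be distinct non-adjacent vertices of a graph $G$. Let $G^+$ be obtained from $G$ by adding a new vertex $m$ whose neighbors are $a$ and $b$. The triple $(G,a,b)$ is \emph{narrow} if $G^+$ is theta-free. A subdivision of a theta is a theta. Hence $(G,a,b)$ is narrow whenever $G$ is an induced subgraph of a theta-free graph that has a path from $a$ to $b$ whose interior is anticomplete to $G\setminus\{a,b\}$.

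We keep the notation of Section~\ref{sec:barrier}. The next lemma concerns two non-adjacent neighbors of $a$ in a narrow triple. It says that, up to a set of bounded stability number, the neighborhood of one of them cuts the other off from $b$.

\begin{lemma}\label{compare}
Let $(G,a,b)$ be narrow, where $a$ and $b$ have no common neighbor. Let $z,z'\in X$ be distinct and non-adjacent. Then there is a set $Z\subseteq D\setminus b$ with $\alpha(Z)\leq10$ such that $D\setminus Z$ does not contain both a path from $b$ to $N(z)$ disjoint from $N(z')$, and a path from $b$ to $N(z')$ disjoint from $N(z)$.
\end{lemma}

\begin{proof}
Let $Z_0$ be the set of vertices of $D$ with at least two neighbors in the stable set $M=\{z,z',b\}$. Then $b\notin Z_0$, and $\alpha(Z_0)\leq6$ by Lemma~\ref{basic}(a). Partition $D\setminus Z_0$ into
$$U=N_D(z)\setminus Z_0,\qquad U'=N_D(z')\setminus Z_0,\qquad C=D\setminus(Z_0\cup U\cup U').$$
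Let $G'$ be obtained from the subgraph induced by $C\cup U\cup U'\cup\{z,z'\}$ by making each of $U$ and $U'$ a clique. Every edge of $G'$ with an end in $C$ is an edge of $G$. Also, $b$ and all its neighbors in $G'$ lie in $C$. Stability numbers below are taken in $G$.

\sta{\label{constr}The set $M$ is constricted in $G'$.}

Suppose that $T$ is a minimal induced tree of $G'$ containing $M$. Since $U\cup\{z\}$ and $U'\cup\{z'\}$ are cliques of $G'$, the tree $T$ has exactly one vertex in each of $U$ and $U'$. So $T$ is an induced tree of $G$, in which $z$ and $z'$ are leaves. Then $T\cup\{m\}$ is an induced tree of $G^+$ whose leaves are exactly $z,z',m$, and together with $a$ it forms a theta. This proves \eqref{constr}.

\medskip

If no component of $G'$ contains $M$, take $Z=Z_0$. Otherwise, apply Theorem~\ref{three} to that component, obtaining $(H,\eta)$. Write $e=e_b$, and let $x$ be the end of $e$ other than $\ell_b$. By Lemma~\ref{transit}(b), $x$ has degree at least two. We define an edge $f$, an end $y$ of $f$ and a set $Z_1$ as follows.
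\begin{itemize}
\item If $b\notin\eta(e,x)$, let $f=e$, $y=x$ and $Z_1=\emptyset$.
\item If $b\in\eta(e,x)$, choose an edge $f=xy$ different from $e$ with $\alpha(\eta(f,x))$ maximum, and let $Z_1=\Pi(x)\setminus(\eta(e,x)\cup\eta(f,x))$.
\end{itemize}
In the second case, the sets $\eta(e',x)$ with $e'\neq e$ consist of neighbors of $b$. So they lie in $C$, and are pairwise complete in $G$. By Lemma~\ref{basic}(c), in both cases we have $Z_1\subseteq D\setminus b$ and $\alpha(Z_1)\leq2$. Moreover, $b\notin\Pi(y)$ in both cases.

Let $I=\eta(f,y)\cap C$ and $O=\Pi(y)\setminus\eta(f,y)$. Then $I$ is complete to $O$ in $G$. If $\alpha(I)\leq2$, let $Z_2=I$. Otherwise, let $Z_2=O$; this is a clique by Lemma~\ref{basic}(b), and it contains neither $z$ nor $z'$, since they have no neighbors in $C$. So $Z=Z_0\cup Z_1\cup Z_2$ is a subset of $D\setminus b$ with $\alpha(Z)\leq10$.

\sta{\label{inpotato}If $D\setminus Z$ contains a path from $b$ to $N(z)$ disjoint from $N(z')$, then $z\in\Pi(y)$.}

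Stop this path at its first vertex $u$ in $U$, and append $z$. We obtain a path $P$ of $G'\setminus Z$ with $P\setminus\{u,z\}\subseteq C$. If $z\in\eta(e)\cup\eta(f)$, then $\ell_z\in\{\ell_b,x,y\}$. Since $\ell_z\neq\ell_b$ and $x$ has degree at least two, we get $\ell_z=y$, as required.

Otherwise, let $p'$ be the first vertex of $P$ in a strip $\eta(e')$ with $e'\notin\{e,f\}$, and let $p$ be the last vertex before $p'$ in $\eta(e)\cup\eta(f)$. Apply Lemma~\ref{transit}(a) to the subpath from $p$ to $p'$. The common end it provides is not $\ell_b$, which has degree one. If $e\neq f$, then it is not $x$ either, because $p'\notin Z_1$. So it is $y$, and we have $p\in\eta(f,y)$ and $p'\in O$. As $P$ avoids $Z_2$, it follows that $Z_2=I$ and $p\notin C$. Hence $p=u$ and $p'=z$. This proves \eqref{inpotato}.

\medskip

The same holds with $z$ and $z'$ exchanged. So if both paths exist, then $z,z'\in\Pi(y)$. By Lemma~\ref{transit}(b), these two vertices lie in different strips. They are therefore adjacent in $G'$, a contradiction. This proves Lemma~\ref{compare}.
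\end{proof}

We can now carry out the recursion. Let $\lambda=2+\kappa'+30\kappa^2$.

\begin{theorem}\label{narrow}
Let $(G,a,b)$ be narrow, and let $k\geq0$ be an integer with $\alpha(G\setminus N[a])\leq2^k$. Then $a$ is separated from $b$ by a set of stability number at most $\lambda(k+1)$.
\end{theorem}

\begin{proof}
We use induction on $k$. Delete $N(a)\cap N(b)$, which has stability number at most two. The triple remains narrow, and $D=G\setminus N[a]$ is unchanged. It now suffices to meet all rays with a subset of $G\setminus\{a,b\}$ of stability number at most $\lambda(k+1)-2$. If $k=0$, the clique $D\setminus b$ does so. Assume that $k\geq1$.

Let $Y_1,Y_2,Y_3,Z$ be as in Theorem~\ref{covers}. Let $Z'$ be the union of $Z$ with the sets given by Lemma~\ref{compare} for the at most $3\kappa^2$ pairs of vertices from different sets $Y_i$. Then $\alpha(Z')\leq\lambda-2$. Call a ray \emph{free} if it is disjoint from $Z'$. We need a set $S\subseteq G\setminus\{a,b\}$ with $\alpha(S)\leq\lambda k$ that meets every free ray. We may assume that a free ray exists, and so each $Y_i$ is non-empty.

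Let $D'=D\setminus Z'$. For $y\in Y_1\cup Y_2\cup Y_3$, let $B_y$ be the component of $D'\setminus N(y)$ containing $b$.

\sta{\label{single}There are distinct non-adjacent $z,z'\in Y_1\cup Y_2\cup Y_3$ such that $B_z\subseteq B_{z'}$ and every free ray meets both $N_D(z)$ and $N_D(z')$.}

Let $y,y'$ lie in different sets $Y_i$. By the choice of $Z'$, either $B_y$ is disjoint from $N(y')$, or $B_{y'}$ is disjoint from $N(y)$. So $B_y\subseteq B_{y'}$ or $B_{y'}\subseteq B_y$. Choose $z\in Y_1\cup Y_2\cup Y_3$ with $|B_z|$ minimum, say $z\in Y_1$. Then choose $z'\in Y_2\cup Y_3$ with $|B_{z'}|$ minimum, say $z'\in Y_2$. It follows that $B_z\subseteq B_{z'}\subseteq B_y$ for every $y\in Y_3$.

Let $R$ be a free ray. It meets $N_D(y)$ for some $y\in Y_3$. So $R\cap D$ is not contained in $B_y$, and hence it is contained in neither $B_z$ nor $B_{z'}$. Since $R\cap D$ is a connected subset of $D'$ containing $b$, it meets both $N(z)$ and $N(z')$. This proves \eqref{single}.

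\medskip

Let $U=N(z)\cap D'$ and $A=D'\setminus(B_z\cup U)$. Then $A$ is anticomplete to $B_z$, and so
$$\alpha(A)+\alpha(B_z)\leq\alpha(D)\leq2^k.$$

Suppose first that $\alpha(B_z)\leq2^{k-1}$. Let $G_1=B_z\cup U\cup\{z\}$. The path $z\dd a\dd m\dd b$ of $G^+$ shows that $(G_1,z,b)$ is narrow, and $G_1\setminus N[z]=B_z$. By induction, some set $S$ with $\alpha(S)\leq\lambda k$ separates $z$ from $b$ in $G_1$. Follow a free ray from $b$ to its first vertex in $U$, which exists by \eqref{single}. Together with $z$, this gives a path from $b$ to $z$ in $G_1$. So every free ray meets $S$.

We may therefore assume that $\alpha(A)\leq2^{k-1}-1$. Let $G_2=A\cup U\cup\{z,z'\}$. The path $z\dd a\dd z'$ shows that $(G_2,z,z')$ is narrow, and $G_2\setminus N[z]=A\cup\{z'\}$ has stability number at most $2^{k-1}$. By induction, some $S\subseteq A\cup U$ with $\alpha(S)\leq\lambda k$ separates $z$ from $z'$ in $G_2$. Note that $a,b\notin S$. By \eqref{single}, every free ray has a vertex $u\in N_D(z')$, and $u\notin B_z$ because $B_z\subseteq B_{z'}$. Follow the ray from $u$ towards $b$. Since $b\in B_z$ and $A$ is anticomplete to $B_z$, it reaches $U$ before it reaches $B_z$. So the ray contains a connected subset of $A\cup U$ with a neighbor of $z'$ and a neighbor of $z$, and hence it meets $S$. This proves Theorem~\ref{narrow}.
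\end{proof}

\begin{proof}[Proof of Theorem~\ref{pair}]
Let $a,b$ be distinct and non-adjacent, and let $k=\lceil\log\alpha(G)\rceil$. Delete $N(a)\cap N(b)$, and let $Y_1,Y_2,Z$ be as in Theorem~\ref{covers}. For $y\in Y_1$ and $y'\in Y_2$, let $G_{yy'}=(D\setminus b)\cup\{y,y'\}$. The path $y\dd a\dd y'$ shows that $(G_{yy'},y,y')$ is narrow. By Theorem~\ref{narrow}, some $S_{yy'}\subseteq D\setminus b$ with $\alpha(S_{yy'})\leq\lambda(k+1)$ separates $y$ from $y'$ in $G_{yy'}$.

If $R$ is a ray disjoint from $Z$, then $R^*$ is a connected subset of $D\setminus b$ that contains a neighbor of some $y\in Y_1$ and a neighbor of some $y'\in Y_2$. So $R$ meets $S_{yy'}$. Consequently, in the original graph, the union of $N(a)\cap N(b)$, $Z$ and all the sets $S_{yy'}$ separates $a$ from $b$. Its stability number is at most $2+\kappa'+\kappa^2\lambda(k+1)$. Since $1\leq k+1\leq2\log(2\alpha(G))$, this proves Theorem~\ref{pair}.
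\end{proof}

\section{Putting everything together}\label{sec:proof}

To pass from tree-independence number to treewidth we use two known results.

\begin{theorem}[Chudnovsky and Seymour \cite{CSbis}]\label{chi}
Every even-hole-free graph $G$ has chromatic number at most $2\omega(G)-1$.
\end{theorem}

\begin{theorem}[Bourneuf, Buci\'c, Cook, Davies \cite{BBCD}; Gir\~ao and Hunter \cite{GH}]\label{degree}
For every graph $F$ there is a polynomial $p$ such that, for every integer $s\geq 1$, every graph with no $K_{s,s}$ subgraph and no induced subdivision of $F$ has average degree at most $p(s)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $G\in\mathcal H_r$. Let $d$ be as in Theorem~\ref{dom}, and let $L=\lceil c\log(2\alpha(G))\rceil$ with $c$ as in Theorem~\ref{pair}. The following claim is an analogue of a step in \cite{TWXV}; compare also \cite{HS,TIVIII}.

\sta{\label{balanced}For every weight function $w$ on $G$ there is a $w$-balanced separator $S$ with $\alpha(S)\leq dL+1$.}

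Call a vertex $v$ \emph{good} if there is a set $S_v\subseteq G\setminus v$ with $\alpha(S_v)\leq L$ such that the component of $G\setminus S_v$ containing $v$ is not big. By Theorem~\ref{pair}, at least one of every two non-adjacent vertices is good. So the vertices that are not good form a clique $K$. By Theorem~\ref{dom} applied to $G\setminus K$, there is a set $Y$ of at most $d$ good vertices such that $G\setminus(K\cup N[Y])$ has no big component. Let $S=K\cup\bigcup_{v\in Y}S_v$.

Suppose that $B$ is a big component of $G\setminus S$. For each $v\in Y$, the set $B$ and the vertex $v$ lie in different components of $G\setminus S_v$, and so $B$ is disjoint from $N[v]$. Thus $B\subseteq G\setminus(K\cup N[Y])$, a contradiction. This proves \eqref{balanced}.

\medskip

By \eqref{balanced} and Lemma~\ref{septotd}, $\ta(G)\leq5(dL+1)$, which gives the first bound.

For the second, we may assume that $\omega=\omega(G)\geq2$. Let $s=\binom{\omega+2}{2}$. By Ramsey's theorem, every set of $s$ vertices of $G$ contains a stable set of size three. So, by Lemma~\ref{basic}(b), $G$ has no $K_{s,s}$ subgraph. Applying Theorem~\ref{degree} with $F=K_{2,3}$ to all induced subgraphs of $G$, we see that $G$ has chromatic number at most $p(s)+1$, which is at most $\omega^{c'}$ for an absolute constant $c'$. Hence $|A|\leq\omega^{c'}\alpha(A)$ for every $A\subseteq V(G)$, and so $\tw(G)\leq\omega^{c'}\,\ta(G)$. Since $\omega\geq2$, the constant factor can be absorbed into the exponent. This proves Theorem~\ref{main}.
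\end{proof}

\begin{proof}[Proof of Theorem~\ref{ehf}]
Even-hole-free graphs belong to $\mathcal H_{r_0}$, so the first bound follows from Theorem~\ref{main}. By Theorem~\ref{chi}, we have $\tw(G)+1\leq(2\omega(G)-1)\,\ta(G)$, which gives the second.
\end{proof}

Let us check that Theorem~\ref{ehf} is tight. For every $\ell\geq1$, the construction of \cite{ST} gives an (even hole, $K_4$)-free graph $G_\ell$ with $2^{O(\ell)}$ vertices and treewidth at least $\ell$. Let $G_{\ell,s}$ be obtained by replacing each vertex by a clique of size $s$, and making the cliques of adjacent vertices complete to each other. A hole uses at most one vertex of each of these cliques, so $G_{\ell,s}$ is even-hole-free. It has clique number at most $3s$ and stability number $2^{O(\ell)}$. Given a tree decomposition of $G_{\ell,s}$, we obtain one of $G_\ell$ by putting a vertex in a bag whenever its whole clique is there. Hence $\tw(G_{\ell,s})\geq s\ell$, which matches the second bound. By Theorem~\ref{chi}, $\ta(G_{\ell,s})\geq\ell/6$, which matches the first.

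\section{Algorithmic consequences}\label{sec:alg}

There is an algorithm that, given $G$ and $k$, runs in time $2^{O(k^2)}n^{O(k)}$ and either reports that $\ta(G)>k$ or returns a tree decomposition whose bags have stability number at most $8k$ \cite{DFGKM}. Given such a decomposition, \textsc{Maximum Weight Stable Set} can be solved in time $n^{O(k)}$ \cite{DMS}. Trying $k=1,2,\dots$ and using Theorem~\ref{main}, we obtain:

\begin{theorem}\label{mwis}
For fixed $r$, \textsc{Maximum Weight Stable Set} can be solved in time $n^{O(\log(2\alpha(G)))}$ for $G\in\mathcal H_r$. In particular, it can be solved in time $n^{O(\log n)}$ on even-hole-free graphs.
\end{theorem}

Similarly, a tree decomposition of width at most $2\tw(G)+1$ can be found in time $2^{O(\tw(G))}n$ \cite{Korhonen}. So Theorems~\ref{ehf} and~\ref{main} imply:

\begin{theorem}\label{twalg}
Consider a problem that can be solved in time $2^{O(k)}n$ when a tree decomposition of width $k$ is given. It can be solved in time $(2\alpha(G))^{O(\omega(G))}n$ on even-hole-free graphs $G$. For fixed $r$ and $t$, it can be solved in polynomial time on the $K_t$-free members of $\mathcal H_r$.
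\end{theorem}

Examples are \textsc{Stable Set}, \textsc{Vertex Cover}, \textsc{Dominating Set}, and $q$-\textsc{Coloring} for fixed $q$; see \cite{Cygan}. The $K_t$-free members of $\mathcal H_r$ have bounded chromatic number, so \textsc{Coloring} is also solvable in polynomial time on them. Our results do not decide whether \textsc{Maximum Weight Stable Set} has a polynomial-time algorithm on all even-hole-free graphs.

\end{document}
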